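# Strange duality in equal ranks on regular surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a smooth complex projective surface with $H^1(S,\mathcal O_S)=0$. Two orthogonal classes $v,w$ in the Grothendieck algebra of $S$ define moduli spaces $M_v,M_w$ of stable sheaves, determinant bundles $\mathcal D_w,\mathcal D_v$, and Le Potier's strange duality morphism $H^0(M_v,\mathcal D_w)^*\to H^0(M_w,\mathcal D_v)$. We prove that this morphism is a nonzero isomorphism when $v$ and $w$ have the same rank $r\ge2$, the sum of their slopes is ample, and both discriminants are large compared with its degree. The Kodaira dimension and the geometric genus of $S$ are arbitrary. The proof uses a residue pairing on a derived space of quotients, and does not require the dimension of either space of sections.

## 1. Introduction

The purpose of this article is to prove Le Potier's strange duality in higher rank on an arbitrary regular surface. Let $S$ be a smooth complex projective surface with $H^1(\mathcal O_S)=0$, with canonical class $K$ and an ample divisor $H$. A class $v\in \mathrm K(S)$ of rank $r>0$ has a slope and a discriminant
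$$\mu(v)=\frac{c_1}{r}\in N^1(S)_{\mathbb R},\qquad \Delta(v)=\frac1r\Big(c_2-\frac{r-1}{2r}c_1^2\Big).$$
A sheaf is *of class $v$* if it has the rank, determinant and Euler characteristic of $v$. We write $M_v$ for the moduli space of $H$-stable sheaves of class $v$.

Let $w$ be a second class of positive rank, and put $D=\mu(v)+\mu(w)$. The classes are *orthogonal* if $\chi(v\cdot w)=0$, that is, if
$$\Delta(v)+\Delta(w)=P(D),\qquad\text{where } P(\xi)=\tfrac12\xi\cdot(\xi-K)+\chi(\mathcal O_S).\tag{1.1}$$
Then $w$ defines a determinant bundle $\mathcal D_w$ on $M_v$, and $v$ defines $\mathcal D_v$ on $M_w$. If $D\cdot H>K\cdot H$, the pairs $(G,F)$ with $H^0(G\otimes F)\neq0$ are the zeros of a section $\theta$ of $\mathcal D_w\boxtimes\mathcal D_v$. This section gives the strange duality morphism
$$\mathrm{SD}_{v,w}:H^0(M_v,\mathcal D_w)^*\longrightarrow H^0(M_w,\mathcal D_v).$$

**Question** (Le Potier [LP]; see [MO2, §1]). *When is $\mathrm{SD}_{v,w}$ an isomorphism?*

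Danila [Da] proved the first cases of Le Potier's conjecture on the plane, where the second class has rank zero. Further cases on rational surfaces are due to Abe [Ab], Yuan [Yu], Göttsche–Yuan [GY] and Bertram–Goller–Johnson [BGJ]. On K3, abelian and certain elliptic surfaces, Marian, Oprea, Bolognese and Yoshioka [MO3, BMOY] treat higher ranks by reducing to Hilbert schemes with Fourier–Mukai transforms.

On an arbitrary surface the known case is that of two Hilbert schemes [MO2, §3]. There the duality reads
$$\Lambda^nH^0(N)^*\cong\Lambda^mH^0(N),\qquad n+m=h^0(N),\tag{1.2}$$
for a line bundle $N$ without higher cohomology. We know of no earlier result on surfaces of general type with both ranks at least two.

Fix $r\ge2$ and a closed cone $\mathcal C\subset N^1(S)_{\mathbb R}$ whose nonzero elements are ample. **From now on $v$ and $w$ are orthogonal classes of rank $r$ with $D\in\mathcal C\setminus\{0\}$.** All constants depend only on $S,H,r,\mathcal C$. The main result is the following.

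**Theorem 1.1.** *There is a constant $a$ such that, if*
$$\Delta(v)\ge a\,D\cdot H\quad\text{and}\quad \Delta(w)\ge a\,D\cdot H,$$
*then $\mathrm{SD}_{v,w}$ is an isomorphism between nonzero vector spaces. In particular the divisors $\{G: H^0(G\otimes F)\ne0\}$, for $F\in M_w$, span the linear system $|\mathcal D_w|$.*

By (1.1), for given determinants $\Delta(v)$ ranges over an interval whose length is quadratic in $D$. The hypothesis removes only a part of linear length at each end. Taking trivial determinants, we obtain the analogue of (1.2) in every rank.

**Corollary 1.2.** *Let $M(r,n)$ be the moduli space of stable sheaves of rank $r$ with trivial determinant and $c_2=n$. Let $N$ be an ample line bundle with class in $\mathcal C$, and let $\mathcal D$ be the determinant bundle defined by the orthogonal class of rank $r$ and determinant $N^{\otimes r}$. If $n+m=r\chi(N)$ and $n,m\ge ra\,N\cdot H$, then*
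$$H^0(M(r,n),\mathcal D)^*\cong H^0(M(r,m),\mathcal D).$$

Section 2 constructs the morphism. Section 3 contains a residue formula, and a computation of determinants which is needed when $p_g>0$. In Section 4 we extend the sections of $\mathcal D_w$ to a derived stack containing very unstable sheaves. In Section 5 we construct a proper family of spaces of quotients over a complete curve. Integration along its fibres gives, in Section 6, the following statement.

**Proposition 1.3.** *There are constants $a,\Delta_1$ such that $\mathrm{SD}_{v,w}$ is injective in each of these cases:*

*i) $\Delta(v)\ge\Delta_1$ and $\Delta(w)\ge a\,D\cdot H$;*

*ii) $K$ is negative on $\mathcal C\setminus\{0\}$, and $\Delta(v),\Delta(w)\ge\Delta_1$.*

The transpose of $\mathrm{SD}_{v,w}$ is $\mathrm{SD}_{w,v}$. Hence i) gives the bijectivity in Theorem 1.1, and in case ii) the morphism is also bijective. By (1.1), on every regular surface it has maximal rank once both discriminants exceed a constant. In Section 7 we prove that $\theta\neq0$, which completes the proof of Theorem 1.1.

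The use of finite Quot schemes for strange duality comes from Belkale [Be] and Marian–Oprea [MO1] on curves, and from [BGJ] on surfaces. Those arguments compare a number of points with a Verlinde number. Here the spaces of quotients need not be finite, and a residue replaces the count. Section 4 follows the quantization theorems of Teleman [Te] and Halpern-Leistner [HL1, HL2].

Equality of the ranks is used in formula (4.1) and in Lemma 6.1. Unequal ranks, and in particular the rank zero case of [Da], are not treated.

## 2. The strange duality morphism

### 2.1. The Grothendieck algebra

We write $x^\vee$ for the derived dual and $\chi(x,y)=\chi(x^\vee\cdot y)$. For classes of positive rank, Riemann–Roch reads
$$\chi(x,y)=\operatorname{rk}x\,\operatorname{rk}y\,\big(P(\mu(y)-\mu(x))-\Delta(x)-\Delta(y)\big).\tag{2.1}$$

Let $Y$ be a smooth projective curve or surface, and let $\alpha$ be the class of a perfect complex on $Y\times T$. We put $\lambda_Y(\alpha)=\det R\mathrm{pr}_{T*}\alpha\in\operatorname{Pic}T$, written additively, and $\lambda=\lambda_S$.

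**Lemma 2.1.** *Let $T$ be the quotient stack of a normal quasi-projective variety by a linearized action of a product of general linear groups. Suppose that $\alpha,\beta$ have rank zero, determinants pulled back from $T$, and Euler characteristic zero on the fibres. Then $\lambda_Y(\alpha\beta)=0$.*

**Proof.** Remove the singular locus and approximate the classifying space as in [EG]. We may then assume that $T$ is a smooth quasi-projective variety.

Write $\alpha=\alpha'+(\det\alpha-1)$ and $\beta=\beta'+(\det\beta-1)$. The projection formula and the hypothesis on Euler characteristics give $\lambda_Y(\alpha\beta)=\lambda_Y(\alpha'\beta')$. The classes $\alpha',\beta'$ have rank zero and trivial determinant, so they lie in the second step of the filtration by codimension of support. This filtration is multiplicative [Fu, Ch. 15]. Thus $\alpha'\beta'$ is supported in codimension at least $4$, and its direct image in codimension at least $2$. The latter has trivial determinant. $\Box$

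### 2.2. Moduli spaces and determinant bundles

Choose a closed convex cone whose nonzero elements are ample, and whose interior contains $H$ and $\mathcal C\setminus\{0\}$. Let $\Omega$ be the compact set of its elements of square $1$. Write
$$D-K=d\,h,\qquad h^2=1,\quad d>0.$$
By (1.1), increasing $a$ and $\Delta_1$ makes $D$ as large as we wish. So we may assume that $d$ is large and that $h\in\Omega$.

Fix an effective divisor $C$ with $C-K$ ample. In case ii) of Proposition 1.3, take instead $C=0$. Fix $0<\varepsilon<1$ such that, for $d$ large,
$$(C-K)\cdot h\ge\varepsilon,\qquad \Gamma\cdot h>r\varepsilon\ \text{ for every curve }\Gamma\subset S.\tag{2.2}$$
Unless stated otherwise, numerical slopes are taken with respect to $h$. We write $\mu_{\min}(G)$ for the least slope of a nonzero torsion-free quotient of $G$. A sheaf is *good* if the trace $\operatorname{Ext}^2(G,G)\to H^2(\mathcal O_S)$ is bijective.

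**Theorem 2.2** (Gieseker–Li [GL], O'Grady [OG]; see [HuL, Ch. 9]). *For $\Delta(v)\ge\Delta_0$, the projective moduli space $\overline M_v$ of semistable sheaves is nonempty, irreducible and normal, of dimension $2r^2\Delta(v)-(r^2-1)\chi(\mathcal O_S)$. The $\mu_H$-stable bundles are dense, and the stable sheaves which are not good have codimension at least $2$. For a fixed line bundle $N$, and $\Delta(v)$ large in terms of $N$, a general $G$ satisfies $H^2(\mathcal End_0(G)\otimes N)=0$.*

Let $\mathfrak U_v$ be the stack of torsion-free sheaves of class $v$ with $\mu_{\min}\ge\mu(v)\cdot h-\varepsilon$. Let $\mathfrak U'_v\subset\mathfrak U_v$ be the open substack of good sheaves which are $\mu$-stable for both $h$ and $H$, and let $M'_v\subset M_v$ be its image.

**Proposition 2.3.** *After increasing $\Delta_0$, the stack $\mathfrak U_v$ is irreducible, normal and of the expected dimension. The complements $\mathfrak U_v\setminus\mathfrak U_v'$ and $\overline M_v\setminus M'_v$ have codimension at least $2$.*

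**Proof.** Consider the sheaves of class $v$ which, for some rational direction $h'\in\Omega$, have a nontrivial filtration with torsion-free $\mu_{h'}$-semistable factors $G_i$ such that $|\xi_i\cdot h'|\le r$, where $\xi_i=\mu(G_i)-\mu(v)$. They include every sheaf of $\mathfrak U_v$ or $\overline M_v$ which is not $\mu$-stable for both $h$ and $H$. Indeed, a sheaf which is $\mu$-stable at only one end of the segment $[h,H]$ is strictly $\mu$-semistable somewhere on it.

The numbers $\operatorname{ext}^2(G_i,G_j)$ are uniformly bounded. Each counts the sections of a $\mu_{h'}$-semistable sheaf of bounded rank and slope. The subsheaf generated by these sections is filtered by rank one sheaves whose determinants are effective of bounded degree, and there are finitely many such determinants.

Put $r_i=\operatorname{rk}G_i$ and $\Delta_i=\Delta(G_i)\ge0$. By deformation theory and (2.1), the stack of these filtrations has dimension at most
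$$-\sum_{i\ge j}\chi(G_i,G_j)+O(1)=r^2\Delta(v)+\sum r_i^2\Delta_i+O\Big(1+\sum\|\xi_i\|\Big).$$
We have $r_i\le r-1$ and $\sum r_i\Delta_i=r\Delta(v)+\frac12\sum r_i\xi_i^2$. The Hodge index theorem gives $\xi_i^2\le O(1)-c\|\xi_i\|^2$, with $c>0$ uniform on $\Omega$. So the dimension is at most $(2r^2-r)\Delta(v)+O(1)$.

Every component of $\mathfrak U_v$ has at least the expected dimension $2r^2\Delta(v)+O(1)$, and $\mathfrak U_v$ is a local complete intersection if equality holds. The assertions now follow from Theorem 2.2 and Serre's criterion. $\Box$

**Lemma 2.4.** *Any finite set of bundles in $M'_v$ occurs in a family of bundles of $M_v'$ parametrized by a smooth connected projective curve.*

**Proof.** Let $M^\circ\subset M'_v$ be the locally free locus. The Donaldson–Uhlenbeck morphism $\gamma$ maps $\overline M_v$ to a projective scheme. It identifies two sheaves exactly when their $\mu_H$-graded sheaves have the same double dual and the same cycle of singularities [HuL, §8.2].

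Thus $\gamma$ is injective on $M^\circ=\gamma^{-1}\gamma(M^\circ)$. Since $r\ge2$, its fibres through the points of $M'_v\setminus M^\circ$ have positive dimension. Hence $\gamma(\overline M_v\setminus M^\circ)$ has codimension at least $2$ in $\gamma(\overline M_v)$. A general complete intersection curve through the given points avoids this set. Its normalization maps to $M^\circ$, and carries a family by Tsen's theorem. $\Box$

If $G$ is the universal sheaf, we put $\mathcal D_w=-\lambda(G\cdot w)$. On any family whose determinant is an external product, this depends only on the rank, determinant and Euler characteristic of $w$. Indeed, two choices of $w$ differ by a zero-cycle of degree zero, and $\lambda(G\cdot\mathcal O_x)=\det G|_x$ is independent of $x\in S$.

Proposition 2.3 gives
$$H^0(M_v,\mathcal D_w)=H^0(\mathfrak U_v,\mathcal D_w),\qquad H^0(\mathfrak U_v,\mathcal O)=\mathbb C.$$
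The first space is also $H^0(\overline M_v,\mathcal D_w)$ whenever $\mathcal D_w$ descends to $\overline M_v$.

### 2.3. Construction of the morphism

For $(G,F)\in\mathfrak U_v\times\mathfrak U_w$ the derived tensor product is a sheaf, and $H^2(G\otimes F)=0$ by Serre duality and comparison of slopes. So $R\Gamma(G\otimes F)$ has amplitude $[0,1]$ and rank zero, and its inverse determinant has a canonical section $\theta$. Lemma 2.1, applied to $G-v$ and $F-w$, identifies this inverse determinant with $\mathcal D_w\boxtimes\mathcal D_v$.

The resulting map $\mathrm{SD}_{v,w}$ sends evaluation at $G$ to $\theta_G=\theta(G,\cdot)$, up to a nonzero scalar.

## 3. Preliminaries: canonical complexes and determinants

### 3.1. Quasi-smooth spaces

A derived stack locally of finite presentation is *quasi-smooth* if the fibres of its tangent complex $\mathbb T$ have no cohomology in degrees $>1$. We use three facts.

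**(a)** For a proper quasi-smooth morphism $\pi:Q\to B$ of derived algebraic spaces there is a trace $\int:R\pi_*\omega_{Q/B}\to\mathcal O_B$, compatible with base change. When $B$ is a point it induces Serre duality [Lu, Ch. 6].

**(b)** If $X$ is quasi-smooth, then $\omega_X\cong(\det\mathbb T_X)^{-1}[\operatorname{rk}\mathbb T_X]$.

**(c)** Let $i:\mathfrak S\to\mathfrak X$ be a closed immersion of quasi-smooth stacks of finite type with affine diagonal. The local cohomology of $\omega_{\mathfrak X}$ along $\mathfrak S$ has an exhaustive increasing filtration with graded pieces $i_*\big(\omega_{\mathfrak S}\otimes\operatorname{Sym}^n(\mathbb T_{\mathfrak S/\mathfrak X}[1])\big)$, $n\ge0$ [GR, vol. II, Ch. 9, §5].

For quasi-projective quotient stacks, (b) is [HL1, Lemma 3.7]; see also [HL2, App. B]. We also use it for an algebraic space $X$, so we recall the argument by deformation to the normal bundle, due in the smooth case to Clausen and Scholze.

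By [Kh, §1], the map $X\to\operatorname{Spec}\mathbb C$ is the fibre over $1$ of a $\mathbb G_m$-equivariant quasi-smooth morphism over $\mathbb A^1$ with source $X\times\mathbb A^1$. The fibre over $0$ is the zero section of the vector bundle stack $\mathbb T_X[1]$. The relative dualizing complex is an invertible filtered complex on $X$. It has a single nonzero graded piece on each connected component, so its fibres over $0$ and $1$ are isomorphic. For the zero section, the formula is pulled back from the universal case over the smooth stack of perfect complexes of amplitude $[0,1]$. There it is the usual formula for a morphism of smooth stacks.

### 3.2. A residue formula

**Proposition 3.1.** *Let $Q$ be a proper quasi-smooth derived algebraic space. Let $\mathcal R$ be a perfect complex on $Q$ of amplitude $[0,1]$ and rank zero, with canonical section $\theta$ of $(\det\mathcal R)^{-1}$. Let $u:\mathcal O_Q\to\mathcal R$ be a section whose derived zero locus $i:Z\to Q$ is quasi-smooth. Then there is an isomorphism $(\omega_Q\otimes\det\mathcal R)|_Z\cong\omega_Z$ for which*
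$$\int_Q\theta\,\tau=\int_Z\tau|_Z\qquad\text{for all }\tau\in H^0(Q,\omega_Q\otimes\det\mathcal R).$$

**Proof.** The stack of such complexes $\mathcal R$ is smooth, with charts the spaces $\mathrm{Mat}_n$ of square matrices [TV]. The stack of pairs $(\mathcal R,u)$ has charts
$$Y_n=\{(\varphi,y)\in\mathrm{Mat}_n\times\mathbb C^n:\ \varphi y=0\}.$$
These are classical complete intersections, with components $\{y=0\}=\mathrm{Mat}_n$ and $\{\det\varphi=0\}$.

By Wiebe's lemma [Wi], the annihilator of the ideal $(y)$ in $\mathcal O_{Y_n}$ is generated by $\det\varphi$. Moreover $\mathcal O_{\mathrm{Mat}_n}$ is a maximal Cohen–Macaulay module over the Gorenstein ring $\mathcal O_{Y_n}$. Hence multiplication by $\det\varphi$ factors uniquely through $\mathcal O_{\mathrm{Mat}_n}$, and the resulting map induces an isomorphism
$$\mathcal O_{\mathrm{Mat}_n}\xrightarrow{\ \sim\ }R\mathcal Hom(\mathcal O_{\mathrm{Mat}_n},\mathcal O_{Y_n}).\tag{3.1}$$
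By uniqueness, the factorization descends to the stack of pairs. Pulling it back to $Q$, we factor $\theta$ as
$$\mathcal O_Q\to i_*\mathcal O_Z\xrightarrow{\ \rho\ }(\det\mathcal R)^{-1}.$$

Locally the pair is given by a map $g:Q\to Y_n$. Its base change $Z\to\mathrm{Mat}_n$ is quasi-smooth, because $Z$ is quasi-smooth and $\mathrm{Mat}_n$ is smooth. Therefore $g$ is quasi-smooth near $Z$, and has finite Tor-dimension there. So (3.1) is preserved by pullback along $g$, and $\rho$ is adjoint to an isomorphism $\mathcal O_Z\cong i^!(\det\mathcal R)^{-1}$.

After tensoring with $\omega_Q\otimes\det\mathcal R$, the map $\rho$ thus becomes the counit $i_*\omega_Z\to\omega_Q$. The counit is compatible with traces, which gives the formula. $\Box$

### 3.3. Infinitesimal twists

Put $\Pi=\operatorname{Spec}\operatorname{Sym}(H^2(\mathcal O_S)^*[1])$. This derived scheme has one point, and $\mathbb T_\Pi=H^2(\mathcal O_S)[-1]$. Since $H^1(\mathcal O_S)=0$, each component of the derived Picard stack of $S$ is $\Pi\times B\mathbb G_m$ (compare [STV]). We denote by $L$ the universal line bundle on $S\times\Pi$ deforming $\mathcal O_S$. The endomorphism of $\Pi$ defined by $L^{\otimes r}$ acts by $r$ on $\mathbb T_\Pi$, so it is an automorphism.

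The determinant of a family of complexes defines a map to $\Pi$, whose derivative is the trace [STV]. To *fix the determinant* means to take the derived fibre of this map; the determinant is then an external product. The derived stack of sheaves of class $v$ with fixed determinant is quasi-smooth, since the trace is surjective. By Proposition 2.3 it is classical along $\mathfrak U_v$.

Let $T$ be a connected stack as in Lemma 2.1. For $\alpha\in\mathrm K(S\times T)$, let $\nu(\alpha)$ be the class of $\lambda(\alpha L)$ in $\operatorname{Pic}(T\times\Pi)/\operatorname{Pic}T$.

**Lemma 3.2.** *In this group,*
$$\lambda(\alpha L^{-1})=-\nu(\alpha),\qquad\nu(\alpha^\vee)=\nu(\alpha),\qquad\nu(\alpha\beta)=\operatorname{rk}(\beta)\,\nu(\alpha)+\operatorname{rk}(\alpha)\,\nu(\beta).$$

**Proof.** Choose a smooth connected curve $\Gamma\subset S$ with $H^{>0}(\mathcal O(\Gamma))=0$. Its equation lifts to a section of $L(\Gamma)$, whose zero locus is a smooth curve over $\Pi$. Coherent cohomology on $\Gamma$ vanishes in degrees $\ge2$. So this curve is isomorphic to $\Gamma\times\Pi$, and every line bundle on it comes from $\Gamma$.

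Let $j:\Gamma\times\Pi\to S\times\Pi$ be the embedding. In K-theory,
$$L=\mathcal O(-\Gamma)+j_*j^*L,\qquad L^{-1}=\mathcal O(\Gamma)-j_*j^*\mathcal O(\Gamma).$$
Since $S$ is regular, $\det\alpha$ is an external product. So $\lambda_\Gamma(j^*\alpha\cdot\mathcal O_x)$ comes from $T$ for each $x\in\Gamma$. Modulo $\operatorname{Pic}T$ we deduce
$$\lambda_\Gamma(j^*\alpha\cdot\kappa)=\operatorname{rk}(\kappa)\,\lambda_\Gamma(j^*\alpha)\qquad\text{for }\kappa\in\mathrm K(\Gamma).\tag{3.2}$$
This proves $\nu(\alpha)=\lambda_\Gamma(j^*\alpha)$ and the first identity. The second follows from (3.2) and Serre duality on $\Gamma$.

For the third we may assume that $\alpha,\beta$ are vector bundles. Let $\alpha_0,\beta_0\in\mathrm K(\Gamma)$ be the classes of the fibres of $j^*\alpha,j^*\beta$. These two families define a map from $T\times\Pi$ to a product of stacks of bundles with fixed determinant on $\Gamma$. That product is smooth, and Lemma 2.1 applies to its open substacks of finite type. Thus $\lambda_\Gamma\big((j^*\alpha-\alpha_0)(j^*\beta-\beta_0)\big)=0$, and (3.2) concludes. $\Box$

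## 4. Extension of sections

Let $\mathfrak X_v$ be the derived stack of sheaves $G$ of class $v$, with fixed determinant, which have no zero-dimensional subsheaf and satisfy
$$\mu_{\min}(G)\ge\mu(v)\cdot h-d+\varepsilon.$$
These sheaves may have one-dimensional torsion. By (2.2), those with $\mu_{\min}\ge\mu(v)\cdot h-\varepsilon$ are torsion-free, so they form the open substack $\mathfrak U_v$.

Let $G\in M'_v$ be a bundle. For $F\in\mathfrak X_w$ we have $\mu_{\min}(F)>\mu(G^\vee\otimes K)\cdot h$, hence $H^2(G\otimes F)=0$. So the determinant of $R\Gamma(G\otimes F)$ defines $\theta_G$ as a section of $\mathcal D_v$ on all of $\mathfrak X_w$.

**Proposition 4.1.** *Assume $\varepsilon(d-\varepsilon)>\chi(\mathcal O_S)$. Let $T$ be a quasi-smooth projective derived scheme, and let $\mathcal L$ be a line bundle on $\mathfrak X_v\times T$. Suppose that, at each point $G=A\oplus A'$, the homotheties of $A$ act on $\mathcal L$ with weight $-\chi(A\cdot w)$. Then restriction is an isomorphism*
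$$R\Gamma(\mathfrak X_v\times T,\mathcal L)\xrightarrow{\ \sim\ }R\Gamma(\mathfrak U_v\times T,\mathcal L).$$
*In particular $H^0(\mathfrak X_v,\mathcal D_w)=H^0(M_v,\mathcal D_w)$.*

**Proof.** We omit the factor $T$, which carries no weights.

*The strata.* For $G\in\mathfrak X_v$, let $A'$ be the last factor of the slope Harder–Narasimhan filtration of $G$ modulo torsion. Call
$$\tau(G)=(\mu(A')\cdot h,\,-\operatorname{rk}A',\,\chi(A'))$$
the type of $G$, and order types lexicographically. The first two entries take finitely many values, and the third is bounded above by Bogomolov's inequality. So every nonempty set of types has a greatest element.

If $G$ has a quotient with invariants $\tau$, then $\tau(G)\le\tau$, and in case of equality that quotient is $A'$. By properness of Quot schemes, the condition $\tau(G)\ge\tau$ therefore defines an open substack $\mathfrak X^{\ge\tau}$.

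Fix a type $\tau$ occurring outside $\mathfrak U_v$. Let $\mathfrak S$ be the derived stack of extensions
$$0\to A\to G\to A'\to0$$
with $G$ of class $v$ and fixed determinant, subject to two open conditions:

- $A'$ is torsion-free and $\mu$-semistable, with invariants $\tau$;
- $A$ has no zero-dimensional subsheaf, and $\mu_{\min}(A)>\mu(A')\cdot h$. We allow $A$ to be a torsion sheaf.

This stack is quasi-smooth. Its truncation is a relative Quot scheme over $\mathfrak X^{\ge\tau}$, whose nonempty fibres are single reduced points because $\operatorname{Hom}(A,A')=0$. So $\mathfrak S\to\mathfrak X^{\ge\tau}$ is a closed immersion onto the locus of type $\tau$. By transfinite descending induction on $\tau$, it suffices to prove that the cohomology of $\mathcal L$ with supports in $\mathfrak S$ vanishes.

*Reduction to a weight.* Let $\mathfrak Z$ be the stack of pairs $(A,A')$. By excision and descent we may work over a quasi-compact open subset of $\mathfrak Z$. We have $\mathbb T_{\mathfrak S/\mathfrak X}=R\mathrm{Hom}(A,A')$. By (b) and (c), it is enough to show that the complexes
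$$\mathcal E_n=\mathcal L\otimes\det R\mathrm{Hom}(A,A')^{-1}\otimes\operatorname{Sym}^n\big(R\mathrm{Hom}(A,A')[1]\big),\qquad n\ge0,$$
have no cohomology on $\mathfrak S$.

The homotheties of $A$ grade every complex on $\mathfrak Z$, and only weight zero contributes to cohomology. The stack $\mathfrak S$ is the total space over $\mathfrak Z$ of $R\mathrm{Hom}(A',A)[1]$, which has weight $1$. Locally it is the quotient of a derived affine cone, whose coordinates have weight $-1$, by a vector group of weight $1$. Suppose that a perfect complex on $\mathfrak S$ has negative weights along the split extensions. The graded Nakayama lemma and the Chevalley–Eilenberg complex then show that its direct image on $\mathfrak Z$ has negative weights.

Along the split extensions, $\mathcal E_n$ has weight $e-n$, where
$$e=-\chi(A\cdot w)+\chi(A,A')=\chi(w^\vee,A')+\chi(v,A')-\chi(A',A').$$
It remains to prove that $e<0$.

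*The weight.* Put $k=\operatorname{rk}A'$ and $\xi=\mu(v)-\mu(A')$. By (2.1),
$$e=rk\big(P(D-\xi)+P(-\xi)-\Delta(v)-\Delta(w)-2\Delta(A')\big)-k^2\big(\chi(\mathcal O_S)-2\Delta(A')\big).$$
Since the ranks are equal, the two discriminants occur only through their sum, which is $P(D)$. Hence
$$e=-rk\,\xi\cdot(dh-\xi)+k(r-k)\big(\chi(\mathcal O_S)-2\Delta(A')\big).\tag{4.1}$$
The number $t=\xi\cdot h$ satisfies $\varepsilon<t\le d-\varepsilon$. The Hodge index theorem gives $\xi\cdot(dh-\xi)\ge t(d-t)\ge\varepsilon(d-\varepsilon)$. Since $\Delta(A')\ge0$, we obtain $e<0$. $\Box$

## 5. The spaces of quotients

We assume the hypotheses of Proposition 1.3. Let $\mathcal G=(G_b)_{b\in B}$ be a family of bundles of $M'_v$ over a smooth connected projective curve $B$. Put $V_1=\mathcal G^\vee(C)$.

The class $w+v^\vee-v^\vee(C)$ has rank $r$, slope $\mu(w)-C$ and discriminant
$$\Delta(w)-C\cdot(D-C).$$
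This is at least $\Delta_0$ if $a$ and $\Delta_1$ are large. So we can choose a good $\mu$-stable bundle $V_2$ of this class. The bundles $V_{1,b}\oplus V_2$ have class $v^\vee+w$, and
$$\mu(V_1)=-\mu(v)+C,\qquad\mu(V_2)=-\mu(v)+D-C.\tag{5.1}$$

We thicken this family in derived directions, so that its space of quotients becomes quasi-smooth. On $B\times\Pi$ let $\mathcal N=R\mathrm{pr}_*(V_2^\vee\otimes V_1\otimes L)$. Choose a vector bundle $W$ on $B$, of rank $m$, with a surjection onto $\mathcal H^2(\mathcal N)$. Since $B$ is a curve, the surjection lifts to a map $W[-2]\to\mathcal N$. Put
$$\mathfrak B=\operatorname{Spec}_{B\times\Pi}\operatorname{Sym}(W^\vee[1]).$$
Its truncation is $B$. The tautological map $\mathcal O_{\mathfrak B}\to W[-1]\to\mathcal N[1]$ defines an extension on $S\times\mathfrak B$:
$$0\to V_1\otimes L\to V\to V_2\to0.$$
At each $b\in B$, its Kodaira–Spencer map sends $W_b$ onto $\operatorname{Ext}^2(V_2,V_{1,b})$.

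Let $Q$ be the derived stack over $\mathfrak B$ of maps $f:V\to F$ such that:

- $F$ is a flat family of sheaves of class $w$ without zero-dimensional subsheaves;
- on each fibre, $f$ is surjective outside a finite set;
- the complex $E=\operatorname{Cone}(f)[-1]$ has fixed determinant.

These maps are a variant of Kollár's quotient husks [Ko], in which $F$ need not be pure.

**Proposition 5.1.**

*i) $Q$ is a derived algebraic space, proper over $B$.*

*ii) The families $G=E^\vee$ and $F\otimes L^{-1}$ define maps $Q\to\mathfrak X_v$ and $Q\to\mathfrak X_w$.*

*iii) The morphism $Q\to B$ is quasi-smooth, and*
$$\omega_{Q/B}\cong\det R\Gamma(G\otimes F)^{-1}\otimes\det W[-m].$$

**Proof.** i) This concerns only the truncation. A map $f$ has no nontrivial automorphisms, since $\operatorname{Hom}(\operatorname{coker}f,F)=0$.

The kernel of $f$ has fixed rank and determinant, and its maximal slope is bounded. By Bogomolov's inequality its Euler characteristic is bounded above. This bounds the length of $\operatorname{coker}f$. So $\operatorname{im}f$ lies in finitely many Quot schemes, and $Q$ is of finite type.

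Let $R$ be a discrete valuation ring over $B$, and let $f_\eta:V_\eta\to F_\eta$ be given over its generic point. Extend $\operatorname{im}f_\eta$ to a flat quotient $I$ of $V_R$. Let $\Sigma$ be a finite subset of the closed fibre which contains the specializations of $\operatorname{Supp}\operatorname{coker}f_\eta$ and the zero-dimensional associated points of the closed fibre of $I$.

Outside $\Sigma$, the sheaves $I$ and $F_\eta$ glue to a flat sheaf. Its associated points lie in the generic fibre and have positive dimension there. Hence its direct image $F$ on $S_R$ is coherent (EGA IV, §5.11). The sheaf $F$ is flat and has depth at least $2$ along $\Sigma$. So its closed fibre has no zero-dimensional subsheaf, and $V_R\to F$ extends $f_\eta$.

Any other extension agrees with this one outside a finite subset of the closed fibre, and has depth at least $2$ there. It is therefore the same extension. This proves properness.

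ii) On a fibre, $F$ has projective dimension at most $1$. So $E$ is a two-term complex of bundles in degrees $0,1$, whose differential is surjective outside a finite set. Its dual $G$ is therefore a torsion-free sheaf, of class $v$.

A torsion-free quotient of $F$ is generically a quotient of $V$, and a torsion-free quotient of $G$ is generically a quotient of $V^\vee$. The required bounds on $\mu_{\min}$ follow from (5.1) and (2.2). Finally, $\det V$ is an external product tensored with $L^{\otimes r}$, so $F\otimes L^{-1}$ has fixed determinant.

iii) There is a triangle
$$\mathbb T_{Q/\mathfrak B}\to R\mathrm{Hom}(E,F)\to H^2(\mathcal O_S)\otimes\mathcal O_Q[-1].\tag{5.2}$$
The second arrow is composition with the connecting map $\partial:F\to E[1]$, followed by the trace. Also $\mathbb T_{\mathfrak B/B}=(H^2(\mathcal O_S)\oplus W)[-1]$. So the formula for $\omega_{Q/B}$ follows from (b), once we know that $Q$ is quasi-smooth.

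Work at a closed point, where $V=V_1\oplus V_2$. We first prove the following claim.

$(*)$ *If $\varphi:V\to V\otimes K$ takes values in $\ker f\otimes K$, then all its components vanish except possibly $V_1\to V_2\otimes K$.*

The component $V_2\to V_1\otimes K$ vanishes by (5.1), as $d$ is large. Since $V_i$ is good, the component $V_i\to V_i\otimes K$ is multiplication by a form $\eta_i\in H^0(K)$. If $\eta_i\ne0$, then $V_i$ embeds in $\ker f\otimes K$. This sheaf has the same rank as $V_i$ and slope $-\mu(v)+K$, which contradicts (5.1) and (2.2). This proves $(*)$.

The map $\operatorname{Ext}^1(E,F)\to H^2(\mathcal O_S)$ in (5.2) is Serre dual to $\eta\mapsto\eta\,\partial$. If $\eta\,\partial=0$, then multiplication by $\eta$ on $E$ extends to a map $V\to E\otimes K$. By $(*)$ the resulting $\varphi$ has square zero, so $\eta=0$. Thus the map is surjective, and
$$H^2(\mathbb T_{Q/\mathfrak B})=\operatorname{Ext}^2(E,F).$$
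There is no cohomology in higher degrees.

The boundary map $W_b\to\operatorname{Ext}^2(E,F)$ is the composite
$$W_b\twoheadrightarrow\operatorname{Ext}^2(V_2,V_1)\to\operatorname{Ext}^2(V,V)\to\operatorname{Ext}^2(E,F).$$
The dual of the last two arrows is
$$\operatorname{Hom}(F,E\otimes K)\to\operatorname{Hom}(V,V\otimes K)\to\operatorname{Hom}(V_1,V_2\otimes K).$$
The first arrow is injective, because $f$ is generically surjective and $\ker f$ is torsion-free. By $(*)$ the composite is injective. So the boundary map is surjective, and $H^2(\mathbb T_{Q/B})=0$. $\Box$

## 6. Injectivity of the morphism $\mathrm{SD}_{v,w}$

We keep the notation of Section 5. On $S\times\mathfrak X_v\times B\times\Pi$ consider the class $\Phi=V_1L+V_2-G^\vee$, and put
$$\mathcal L=-\lambda(G\cdot\Phi)+\lambda(v\cdot\Phi\cdot L^{-1})\in\operatorname{Pic}(\mathfrak X_v\times B\times\Pi).$$
On $S\times Q$ the class $\Phi$ becomes $[F]$. Proposition 5.1 therefore gives
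$$\omega_{Q/B}\cong\mathcal L\otimes\mathcal D_v\otimes\det W[-m],\tag{6.1}$$
where $\mathcal D_v$ is pulled back from $\mathfrak X_w$.

**Lemma 6.1.** *The bundle $\mathcal L$ satisfies the weight condition of Proposition 4.1. Its restriction to $\mathfrak U_v\times B\times\Pi$ is isomorphic to the pullback of $\mathcal D_w$.*

By this lemma and Proposition 4.1, each $s\in H^0(M_v,\mathcal D_w)$ extends uniquely to a section $\tilde s$ of $\mathcal L$. Likewise each $t\in H^0(M_w,\mathcal D_v)$ extends uniquely to a section $\tilde t$ on $\mathfrak X_w$. The top piece of $\operatorname{Sym}(W^\vee[1])$ defines a section $\delta\in H^0(\mathfrak B,\det W[-m])$. Using (6.1), we set
$$\langle s,t\rangle=\int_{Q/B}\delta\,\tilde s\,\tilde t\ \in\ H^0(B,\mathcal O_B)=\mathbb C.$$
This is a bilinear form. Because $B$ is complete and connected, it can be computed on any fibre $Q_b$.

**Lemma 6.2.** *For each $b\in B$, trivialize the fibre of $\mathcal D_w$ at $G_b$. There is a constant $c_b\ne0$ such that*
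$$\langle s,\theta_{G_b}\rangle=c_b\,s(G_b)\qquad\text{for all }s\in H^0(M_v,\mathcal D_w).$$

**Proof of Proposition 1.3.** The space $H^0(M_v,\mathcal D_w)$ is finite-dimensional by Proposition 2.3. Since $M_v$ is integral, there are bundles $G_1,\dots,G_p\in M'_v$ whose evaluations form a basis of its dual. By Lemma 2.4 they occur in one family $\mathcal G$ as above. Lemma 6.2 shows that $\theta_{G_1},\dots,\theta_{G_p}$ are linearly independent. Up to nonzero scalars, these are the images of the basis under $\mathrm{SD}_{v,w}$. $\Box$

**Proof of Lemma 6.1.** Up to a line bundle from $B\times\Pi$,
$$\mathcal L=-\lambda\big(G\cdot(V_1L+V_2)\big)+\lambda(G\cdot G^\vee)-\lambda(v\cdot G^\vee L^{-1}).$$
At $G=A\oplus A'$ the three terms have weights
$$-\chi(A\cdot w)-\chi(v,A),\qquad\chi(v,A)-\chi(A,v),\qquad\chi(A,v).$$
Their sum is $-\chi(A\cdot w)$.

Let $T=\mathfrak U_v\times B$. Since $B$ is a curve, $\operatorname{Pic}(B\times\Pi)=\operatorname{Pic}B$. So $\nu$ vanishes on classes coming from $S\times B$. By Lemma 3.2, the class of $\mathcal L$ modulo $\operatorname{Pic}T$ is
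$$-\nu(G\cdot V_1)+\nu(v\cdot G^\vee)=-r\,\nu(G)+r\,\nu(G)=0.$$
Hence $\mathcal L|_{T\times\Pi}$ is the pullback of $\mathcal L|_T=-\lambda((G-v)\cdot\Phi)$. On $S\times T$, Lemma 2.1 applies to $G-v$ and $\Phi-w$. It gives $\mathcal L|_T=-\lambda((G-v)\cdot w)=\mathcal D_w$. $\Box$

**Proof of Lemma 6.2.** We compute on $Q_b$. The complex
$$\mathcal R=R\mathrm{Hom}(G_b^\vee\otimes L,F)=R\Gamma(G_b\otimes F\otimes L^{-1})$$
has amplitude $[0,1]$ and rank zero, as noted at the start of Section 4. By uniqueness of extensions, its canonical section is the pullback of $\tilde\theta_{G_b}$. The equation of $C$ gives a section $u$ of $\mathcal R$, namely the composite
$$G_b^\vee\otimes L\to V_1\otimes L\to V\xrightarrow{\ f\ }F.$$

We determine the derived zero locus $Z$ of $u$. Let $F_0$ be the cone of $G_b^\vee\otimes L\to V$ on $S\times\mathfrak B_b$. A map $f$ together with a null-homotopy of $u$ is the same as a map $F_0\to F$.

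At the closed point, $F_0=G_b^\vee(C)|_C\oplus V_2$. This sheaf has class $w$ and no zero-dimensional subsheaf. Consider a map $F_0\to F$ which is surjective outside a finite set. Its kernel has rank zero and degree zero, hence vanishes. Since the Euler characteristics agree, the map is an isomorphism. A map of families which is an isomorphism on closed fibres is an equivalence.

Thus, before the determinant of $E$ is fixed, the zero locus is $\mathfrak B_b$ itself, with $E=G_b^\vee\otimes L$. The determinant of this family is classified by the automorphism $L\mapsto L^{\otimes r}$ of $\Pi$. Fixing it gives
$$Z=\operatorname{Spec}\operatorname{Sym}(W_b^\vee[1]).$$
This is quasi-smooth, so Proposition 3.1 applies with $\tau=\delta\tilde s$:
$$\langle s,\theta_{G_b}\rangle=\int_Z\delta\,\tilde s|_Z.$$

Since $H^0(Z,\mathcal O_Z)=\mathbb C$, the section $\tilde s|_Z$ is $s(G_b)$ times a fixed generator of $\mathcal L|_Z$. The product of this generator with $\delta$ is a nonzero element of the line $H^0(Z,\omega_Z)=H^0(Z,\mathcal O_Z)^*$. Its trace is the required constant $c_b\neq0$. $\Box$

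## 7. Non-vanishing of the section $\theta$

**Proposition 7.1.** *Under the hypotheses of Theorem 1.1, with $a$ large, a general pair $(G,F)\in M_v\times M_w$ satisfies $H^*(G\otimes F)=0$.*

**Proof.** By Proposition 2.3 it is enough to find one such pair in $\mathfrak U_v\times\mathfrak U_w$.

*First suppose that both determinants are $r$-th powers.* Twisting $v$ and $w$ by opposite line bundles, we may assume $\det v=\mathcal O$ and $\det w=N^{\otimes r}$. The integers $n=r\Delta(v)$ and $m=r\Delta(w)$ satisfy $n+m=r\chi(N)$.

Fix a smooth connected curve $\Gamma\subset S$ of genus at least $2$. Write
$$n=rn_0+n',\qquad m=rm_0+m',\qquad n'+m'=r\chi(N|_\Gamma),\qquad|n'-m'|\le 2r.$$
For $a$ large, the numbers $n',m'$ are large and $n_0,m_0\ge0$. Also $n_0+m_0=\chi(N(-\Gamma))$, and $N(-\Gamma)$ has no higher cohomology. So for general sets $X,Y$ of $n_0$ and $m_0$ points, $I_{X\cup Y}\otimes N(-\Gamma)$ has no cohomology.

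Let $G_\Gamma,F_\Gamma$ be general bundles of rank $r$ on $\Gamma$, of degrees $-n',-m'$. By Hirschowitz's theorem, a tensor product of general bundles on a curve is non-special [RT, Theorem 1.2]. So $G_\Gamma\otimes F_\Gamma\otimes N$, which has Euler characteristic zero, has no cohomology.

The duals of $G_\Gamma$ and $F_\Gamma$ are globally generated. Hence both bundles embed in $\mathcal O_\Gamma^{\,r}$, with cokernels of disjoint supports. Let $G\subset I_X^{\oplus r}$ and $F\subset I_Y^{\oplus r}\otimes N$ be the inverse images of $G_\Gamma$ and $F_\Gamma\otimes N$. They are $\mu$-semistable, of classes $v$ and $w$. The exact sequence
$$0\to\big(I_{X\cup Y}\otimes N(-\Gamma)\big)^{\oplus r^2}\to G\otimes F\to G_\Gamma\otimes F_\Gamma\otimes N\to0$$
shows that $H^*(G\otimes F)=0$.

*Reduction to this case.* Fix finitely many smooth connected curves representing the classes of $\operatorname{Pic}S/r\operatorname{Pic}S$. Let $\Gamma$ now be the one representing $\det v$. Then
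$$\Gamma\cdot c_1(w)\equiv c_1(v)\cdot c_1(w)\equiv\chi(v\cdot w)=0\pmod r.$$
So there are line bundles $J$ on $\Gamma$ with $\chi(J\cdot w)=r\chi(J)+\Gamma\cdot c_1(w)=0$. The class $v'=v-[J]$ is orthogonal to $w$, and its determinant is an $r$-th power. By (1.1), $\Delta(v')=\Delta(v)+O(D\cdot H)$. Thus $(v',w)$ satisfies our hypotheses, with a slightly larger cone and with $a$ decreased by a constant.

Suppose that the proposition holds for $(v',w)$, and let $(G',F)$ be a general pair. By Theorem 2.2, $H^2(\mathcal End_0(F)(-\Gamma))=0$. So $F|_\Gamma$ is a general bundle with its determinant, and $J\otimes F$ has no cohomology for general $J$.

The sheaf $G'\oplus J$ belongs to $\mathfrak X_v$, and $\theta_F$ does not vanish there. By Proposition 4.1, $\theta_F$ is nonzero on $\mathfrak U_v$. So the proposition holds for $(v,w)$.

Applying this reduction to $v$ and then to $w$ brings us to the first case. $\Box$

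Propositions 1.3 and 7.1 prove Theorem 1.1. Corollary 1.2 is the case $\det v=\mathcal O$, $\det w=N^{\otimes r}$. Indeed, twisting by $N$ identifies the $\mu$-stable loci of $M(r,m)$ and $M_w$, and their complements have codimension at least $2$.
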